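\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\BPs}{BP\langle s\rangle}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}
\title{Dimensions of Morava $K$-theories of spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55N22; Secondary 55N20, 55P60}
\keywords{Morava $K$-theory, Brown-Peterson cohomology, suspension spectra,
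stably dualizable groups}

\begin{abstract}
Fix a prime $p$ and let $K(n)$ denote Morava $K$-theory of height $n\geq1$.
We show that for every space $X$ the dimension of $K(n)_*(X)$ is a
non-decreasing function of~$n$. In particular, a space that is $K(n)$-locally
stably dualizable remains so at all lower positive heights, which answers a
question of Rognes. We also prove that the supremum of these dimensions is the
dimension of $H_*(X;\F_p)$, so a space whose Morava $K$-theories have bounded
dimension has finite mod~$p$ homology. Our results hold at all primes and need
no finite type or connectivity assumption.
\end{abstract}

\maketitle

\section{Introduction}

For a prime $p$ and $n\geq1$, the Morava $K$-theory spectrum $K(n)$ has the
graded field
\[
K(n)_*=\F_p[v_n^{\pm1}]
\]
as its coefficient ring, with $v_n$ in degree $2p^n-2$. For a space or
spectrum $X$ we write $d_n(X)$ for the dimension of $K(n)_*(X)$ over this
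field, viewed as a cardinal. For $i\in\Z/(2p-2)$ we write $d_n^i(X)$ for the
number of elements of a homogeneous basis whose degree is congruent to~$i$.

If $X$ is a finite complex, then $d_n(X)\leq d_{n+1}(X)$ by a theorem of
Ravenel~\cite[theorem~2.11]{Ra}, and for large $n$ the Atiyah-Hirzebruch
spectral sequence gives $d_n(X)=\dim H_*(X;\F_p)$. Both statements fail for
connective spectra of finite type: the connective cover of $K(n)$ is
$K(n+1)$-acyclic, and $H\F_p$ is acyclic for every $K(n)$. Spaces are better
behaved. Bousfield~\cite[theorem~1.1]{Bo} proved that a $K(n)$-acyclic space
is $K(m)$-acyclic for $1\leq m\leq n$, and Wilson~\cite{W2} gave another proof
for spaces of finite type.

In his work on stably dualizable groups, Rognes~\cite[remark~2.2.5]{Ro} asks
whether Bousfield's theorem remains true with `finite' in place of `trivial':
if $K(n)_*(X)$ is finite dimensional for a space $X$, must $K(m)_*(X)$ be
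finite dimensional for $1\leq m<n$? Our first result answers this question by
extending Ravenel's inequality to all spaces.

\begin{thm}\label{thm:main}
Let $X$ be a space and let $1\leq m\leq n$. Then
\[
d_m^i(X)\leq d_n^i(X)\qquad\text{for all } i\in\Z/(2p-2).
\]
Hence if $K(n)_*(X)$ is finite dimensional, or is concentrated in even
degrees, then the same holds for $K(m)_*(X)$.
\end{thm}

Our second result identifies the limit of this non-decreasing sequence.

\begin{thm}\label{thm:limit}
For every space $X$,
\[
\sup_{n\geq1}d_n(X)=\dim_{\F_p}H_*(X;\F_p).
\]
In particular, $H_*(X;\F_p)$ is finite if and only if the $d_n(X)$ have a
common finite bound.
\end{thm}

The case of Theorem~\ref{thm:limit} in which all $d_n(X)$ vanish is known; it
follows from the theorem of Hopkins and Ravenel~\cite{HR} that suspension
spectra are harmonic. The common bound is needed, since for $X=B\Z/p$ each
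$d_n(X)$ is finite.

The earlier work closest to ours is that of Ravenel, Wilson and
Yagita~\cite{RWY}. They show that if a space of finite type has even Morava
$K$-theory at infinitely many heights, then it does so at all positive heights.
We take from~\cite{RWY,W2} the idea of comparing heights by means of Quillen's
theorem on the degrees of generators in complex cobordism. Here that theorem
produces maps from $P(m)\wedge X$ to free $P(m)$-modules which detect any given
finite part of $K(m)_*(X)$, and Theorem~\ref{thm:main} follows by base change
to $\F_p[v_m,v_n^{\pm1}]$. For Theorem~\ref{thm:limit} we show that
$P(m)^*(X)$ is free if $d_n(X)$ is finite and constant for $n\geq m$, and then
use Wilson's splitting theorem to pass to ordinary homology.

In Section~\ref{sec:local} we draw the consequences for stably dualizable
groups. There we also show that $K(n)$-localization of a suspension spectrum
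is injective on $K(m)$-homology for $1\leq m\leq n$. Our methods depend on
complex orientations and say nothing about the telescopic analogues of these
results.

Throughout, a \emph{space} is a pointed CW complex with any number of cells,
and homology and cohomology are reduced. The unreduced statements follow by
adding a disjoint base point. We do not distinguish in notation between a
space and its suspension spectrum.

\section{The spectra $P(m)$}\label{sec:Pm}

We begin by setting up the spectra that we need, in a way that includes the
prime~$2$. Let $MU$ be the $p$-local complex cobordism spectrum. We work in the
derived category of $MU$-modules~\cite{EKMM}.

Put $v_0=p$ and let $v_1,v_2,\ldots\in MU_*$ be the images of the Hazewinkel
generators under Quillen's splitting $BP\lra MU$. Extend $v_1,v_2,\ldots$ to a
set of polynomial generators by elements $x_k$ in the kernel of
$MU_*\lra BP_*$. The ideals $I_m=(v_0,\ldots,v_{m-1})$ are invariant. For an
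$MU$-module $M$, we write $M/(a_1,a_2,\ldots)$ for the smash product over $MU$
of $M$ with the cofibres $MU/a_j$. Then $BP=MU/(x_k)$, and for $1\leq m\leq n$
and $s\geq 0$ we set
\begin{align*}
R(m)&=MU/(v_0,\ldots,v_{m-1}), & P(m)&=BP\wedge_{MU}R(m),\\
E(m,n)&=v_n^{-1}P(m)/(v_j:j>n), & \BPs&=BP/(v_j:j>s).
\end{align*}
Thus
\[
P(m)_*=\F_p[v_m,v_{m+1},\ldots],\qquad
E(m,n)_*=\F_p[v_m,\ldots,v_{n-1},v_n^{\pm1}],
\]
and we have $K(n)=E(n,n)$ and $H\F_p=\hocolim_m P(m)$.

Each $MU/v_j$ and each $MU/x_k$ admits the structure of an associative
$MU$-algebra~\cite{St,A}. We fix such structures and give the spectra above
the resulting smash product structures. Their products need not be
commutative, but the action of their coefficient rings on homology and
cohomology is induced by that of $MU_*$.

\medskip\noindent
\textbf{Notation}. When $m\geq1$ is fixed, we abbreviate $P(m)$ to $P$ and
$v_m^{-1}P(m)$ to $B$.

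\begin{lem}\label{lem:retract}
There are a finite spectrum $F$ and a map $F\lra R(m)$ such that the composite
\[
BP\wedge F\lra BP\wedge R(m)\lra BP\wedge_{MU}R(m)=P
\]
has a section as a map of $MU$-modules.
\end{lem}
\begin{proof}
Write $R=R(m)$ and regard $MU\wedge R$ as an $MU$-algebra through its left
factor. As $I_m$ is invariant, $v_j\cdot1=0$ in $\pi_*(MU\wedge R)$ for $j<m$.
So the unit extends to maps $MU/v_j\lra MU\wedge R$. Their product is an
$MU$-module map $R\lra MU\wedge R$ which preserves~$1$. Since $R$ is a finite
cell $MU$-module, this map factors through $MU\wedge F$ for some finite
spectrum $F$ mapping to~$R$. The composite
\[
R\lra MU\wedge F\lra MU\wedge R\lra R
\]
with the action map preserves $1$, and $R_*$ is a cyclic $MU_*$-module. Hence
this composite is an equivalence. Now apply $BP\wedge_{MU}(-)$.
\end{proof}

The next lemma is a form of results of Johnson and Wilson~\cite{JW} and of
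Yagita~\cite{Y}. It applies in particular to the modules $P_*(W)$ themselves,
and by Spanier-Whitehead duality it holds for cohomology as well.

\begin{lem}\label{lem:exact}
Let $g\colon W\lra W'$ be a map of finite spectra, let $N$ be the kernel, image
or cokernel of $P_*(g)$, and let $n\geq m$.
\begin{itemize}
\item[(a)] The $P_*$-module $N$ is finitely presented, and $v_m^{-1}N$ is a
projective $B_*$-module whose rank is the dimension of
$K(m)_*\otimes_{P_*}N$.
\item[(b)] There is a natural isomorphism
$E(m,n)_*\otimes_{P_*}P_*(W)\cong E(m,n)_*(W)$. It identifies
$E(m,n)_*\otimes_{P_*}N$ with the kernel, image or cokernel of $E(m,n)_*(g)$,
respectively.
\end{itemize}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:retract}, $P_*(W)$ is a natural direct summand of
$BP_*(F\wedge W)$. It is therefore a natural direct summand of the submodule of
elements annihilated by $I_m$. That submodule is a finitely presented
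$BP_*BP$-comodule, because $I_m$ is invariant and $BP_*$ is coherent. So $N$ is
a direct summand, as a module, of a finitely presented comodule annihilated
by~$I_m$. By Landweber's filtration theorem~\cite{L}, such a comodule has a
finite filtration whose quotients are suspensions of modules $P(j)_*$ with
$m\leq j<\infty$. Since $v_m^{-1}P(j)_*$ is $B_*$ or zero, this proves~(a).

The Koszul complex on $v_m,\ldots,v_{j-1}$ resolves $P(j)_*$ over $P_*$. In
$E(m,n)_*$ this sequence is regular if $j\leq n$ and contains a unit if $j>n$.
Hence
\[
\Tor^{P_*}_s(E(m,n)_*,N)=0\qquad(s>0).
\]
The K\"unneth spectral sequence for $E(m,n)\wedge_P(P\wedge W)$ therefore
collapses. Moreover, the short exact sequences relating the kernel, image and
cokernel of $P_*(g)$ remain exact after tensoring with $E(m,n)_*$.
\end{proof}

Passing to colimits, we obtain $K(m)_*(X)\cong K(m)_*\otimes_{P_*}P_*(X)$ for
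every spectrum~$X$. So each homogeneous element of $K(m)_*(X)$ lifts to
$P_*(X)$ after multiplication by a power of~$v_m$.

A class $c\in P^k(X)$ extends to a map of left $P$-modules
\[
c_\sharp\colon P\wedge X\lra\Sigma^kP.
\]
For $y\in P_e(X)$ we put $\pair{c}{y}=c_\sharp(y)\in P_{e-k}$. This pairing is
$P_*$-bilinear. If $W$ is a finite spectrum, then $B_*(W)$ is projective by
Lemma~\ref{lem:exact}, so the universal coefficient spectral sequence
of~\cite{EKMM} shows that the pairing induces an isomorphism
\begin{equation}\label{eq:uct}
v_m^{-1}P^*(W)=B^*(W)\cong\Hom_{B_*}(B_*(W),B_*).
\end{equation}

\section{Some results on the cohomology of spaces}\label{sec:unstable}

We use two classical theorems that distinguish spaces from spectra.

\begin{thm}[{Quillen~\cite[theorem~5.1]{Q}}]\label{thm:quillen}
For a finite complex $W$, the $BP_*$-module $BP^*(W)$ is generated by elements
of non-negative cohomological degree.
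\end{thm}

\begin{thm}[{Wilson~\cite{W1}, see also~\cite[section~22]{BJW}}]
\label{thm:wilson}
For a space $Y$, the reduction map $BP^k(Y)\lra\BPs^k(Y)$ is surjective if
$k<2(1+p+\cdots+p^s)$.
\end{thm}

Quillen states his theorem for complex cobordism, and the version above
follows by base change. Its analogue for $P(m)$ is proved in~\cite{RWY,BW}. We
need only some lower bound for the degrees of generators that is independent
of the complex, and Lemma~\ref{lem:retract} supplies one. The point of the next
result is that a single subcomplex $X_1$ serves for all degrees at once.

\begin{prop}\label{prop:images}
Let $X$ be a space and $X_0\subseteq X$ a finite subcomplex. Then there is a
finite subcomplex $X_1\supseteq X_0$ such that $P^*(X)$ and $P^*(X_1)$ have the
same image in $P^*(X_0)$. Every larger finite subcomplex has this property too.
\end{prop}
\begin{proof}
Take $F$ as in Lemma~\ref{lem:retract} and choose $a$ such that the $a$-fold
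suspension of its dual is the suspension spectrum of a finite complex~$Y$. For
a finite complex $W$, the module $P^*(W)$ is a direct summand of
$BP^{*+a}(W\wedge Y)$. By Theorem~\ref{thm:quillen} it is generated in degrees
at least~$-a$.

For a finite subcomplex $W\supseteq X_0$, let $Q_W$ be the image of $P^*(W)$ in
$P^*(X_0)$. This module is generated by its intersection with
\[
\bigoplus_{k\geq-a}P^k(X_0).
\]
The displayed group is finite: each $P^k(X_0)$ is finite because $m\geq1$, and
it vanishes for $k>\dim X_0$. Choose $X_1$ so that the intersection has the
least possible order. Then $Q_W=Q_{X_1}$ for all finite $W\supseteq X_1$.

Since the groups $P^k(W)$ are finite, their higher derived limits vanish, and
\begin{equation}\label{eq:lim}
P^k(X)=\lim_W P^k(W),
\end{equation}
where $W$ runs over the finite subcomplexes of~$X$. The preimages in the groups
$P^k(W)$ of a homogeneous element of $Q_{X_1}$ form a cofiltered system of
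non-empty finite sets. Its limit is non-empty, so the element comes
from~$P^k(X)$.
\end{proof}

\begin{cor}\label{cor:det}
Let $X$ be a space, and let $y_1,\ldots,y_r\in P_*(X)$ be homogeneous elements
whose images in $K(m)_*(X)$ are linearly independent. Then there are
homogeneous classes $c_1,\ldots,c_r\in P^*(X)$ such that
\[
\det\bigl(\pair{c_j}{y_l}\bigr)\in\F_p[v_m,v_{m+1},\ldots]
\]
contains a monomial $v_m^b$, $b\geq0$, with non-zero coefficient.
\end{cor}
\begin{proof}
Lift the $y_l$ to a finite subcomplex $X_0$ and take $X_1$ as in
Proposition~\ref{prop:images}. The $y_l$ have linearly independent images in
$K(m)_*(X_1)=K(m)_*\otimes_{B_*}B_*(X_1)$. As $B_*(X_1)$ is finitely generated
projective, \eqref{eq:uct} shows that the classes in $P^*(X_1)$ span the dual
of $K(m)_*(X_1)$. So we can choose $r$ of them for which the determinant has
non-zero image in $K(m)_*$, and this is the stated condition. The determinant
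depends only on the restrictions of these classes to $X_0$, and those
restrictions extend to~$X$.
\end{proof}

\begin{cor}\label{cor:dual}
Let $X$ be a space for which $d=d_m(X)$ is finite. Then $B_*(X)$ is a finitely
generated projective $B_*$-module of rank $d$, and its dual is generated by the
functionals $\pair{c}{-}$ with $c\in P^*(X)$.
\end{cor}
\begin{proof}
Choose a finite subcomplex $X_0$ for which $K(m)_*(X_0)\lra K(m)_*(X)$ is
surjective, and let $W\supseteq X_0$ be a finite subcomplex. For every
sufficiently large finite $W'\supseteq W$, both $K(m)_*(X_0)$ and $K(m)_*(W)$
have $d$-dimensional image in $K(m)_*(W')$. By Lemma~\ref{lem:exact}, the
images of $B_*(X_0)$ and $B_*(W)$ in $B_*(W')$ are then direct summands of
rank~$d$. One contains the other, so they agree. Thus $B_*(X_0)\lra B_*(X)$ is
surjective.

Take $X_1$ as in Proposition~\ref{prop:images}, and so large that the image $L$
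of $B_*(X_0)$ in $B_*(X_1)$ has rank~$d$. For finite $W\supseteq X_1$, the
module $L$ maps onto the image of $B_*(X_0)$ in $B_*(W)$. This is a surjection
of projective modules of rank $d$, hence an isomorphism. Therefore
$L\cong B_*(X)$.

A functional on $L$ extends to $B_*(X_1)$. By~\eqref{eq:uct}, after
multiplication by a power of $v_m$ it is given by a class in $P^*(X_1)$. We may
replace this class by one in $P^*(X)$ with the same restriction to~$X_0$.
\end{proof}

The last result of this section is needed only for Theorem~\ref{thm:limit}. It
is closely related to the Conner-Floyd conjecture, proved by Ravenel and
Wilson~\cite{RW}. The lift of an iterated Bockstein which appears in the proof
is of the kind studied by Tamanoi~\cite{T}.

\begin{prop}\label{prop:torsion}
Let $X$ be a space and let $C$ be an $MU$-module with $v_j^{-1}C\simeq*$ for
all $j\geq0$. For every $MU$-module map $C\lra P\wedge X$, the composite
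\[
\pi_*(C)\lra P_*(X)\lra H_*(X;\F_p)
\]
is zero.
\end{prop}
\begin{proof}
The spectrum $BP\wedge R(m)$ is connective with $\pi_0=\F_p$, so it has only
one unit-preserving map to $H\F_p$. Hence the composite
$BP\wedge F\lra P\lra H\F_p$ factors through $H\F_p\wedge F$. A suspension of
$F\wedge X$ is the suspension spectrum of a space~$Y$. Using the section from
Lemma~\ref{lem:retract} and suspending $C$, we see that it suffices to prove
the corresponding assertion for an $MU$-module map $g\colon C\lra BP\wedge Y$.

Suppose that $z\in\pi_s(C)$ has non-zero image in $H_s(Y;\F_p)$, and choose
$x\in H^s(Y;\F_p)$ which takes the value $1$ on this image. The top cell of
$R(s+1)$ has dimension $t=\sum_{j=0}^s(2p^j-1)$, and projection onto it gives a
map of left $BP$-modules
\[
\delta\colon H\F_p=\BPs\wedge_{MU}R(s+1)\lra\Sigma^t\BPs.
\]
As $s+t=2(1+p+\cdots+p^s)-1$, Theorem~\ref{thm:wilson} shows that $\delta x$
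lifts to a class $w\in BP^{s+t}(Y)$. Let $x_\sharp$ and $w_\sharp$ be the
$BP$-linear extensions of $x$ and $w$ to $BP\wedge Y$. Then $w_\sharp$ reduces
to $\delta x_\sharp$.

For a finite cell $MU$-module $M$, each element of the graded group $[M,C]_*$
of $MU$-module maps is annihilated by a power of any given~$v_j$. So we can
extend $z$, one factor at a time, to a map $\zeta\colon\Sigma^sM\lra C$, where
\[
M=MU/J,\qquad J=(v_0^{b_0},\ldots,v_s^{b_s}),\qquad b_j\geq1.
\]
Up to a shift of degree, projection onto the top cell of $M$ identifies
$[M,BP]_*$ with $BP_*/J$ and $[M,\BPs]_*$ with $\BPs_*/J$. A power of $v_{s+1}$
annihilates $\zeta$, while $v_{s+1}$ acts injectively on $BP_*/J$. Hence
$w_\sharp g\zeta=0$, and so $\delta x_\sharp g\zeta=0$.

On the other hand, $x_\sharp g\zeta$ is the $s$-fold suspension of the unique
$MU$-module map $M\lra H\F_p$ which preserves~$1$. That map factors through the
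smash product $M\lra R(s+1)$ of the maps $MU/v_j^{b_j}\lra MU/v_j$ which are
the identity on the bottom cell and multiplication by $v_j^{b_j-1}$ on the top
cell. Therefore $\delta x_\sharp g\zeta$ corresponds to
\[
\pm v_0^{b_0-1}\cdots v_s^{b_s-1}\in\Z_{(p)}[v_1,\ldots,v_s]/J.
\]
This element is non-zero, and we have a contradiction.
\end{proof}

\section{Monotonicity in the height}\label{sec:mono}

We now compare two heights $1\leq m<n$ through the $MU$-module
\[
T=v_n^{-1}P/(v_j: j>m,\ j\neq n),\qquad T_*=\F_p[v_m,v_n^{\pm1}].
\]
The cofibre of multiplication by $v_m$ on $T$ is $K(n)$. We will use the fact
that setting $v_n=1$ is an exact functor on graded modules on which $v_n$ acts
invertibly; it amounts to reducing the grading modulo $2p^n-2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that $d_m^i(X)\geq r$ implies $d_n^i(X)\geq r$ for finite~$r$.
Choose $y_1,\ldots,y_r\in P_*(X)$ of degrees congruent to $i$ whose images in
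$K(m)_*(X)$ are linearly independent, and choose $c_1,\ldots,c_r$ as in
Corollary~\ref{cor:det}. The maps $(c_j)_\sharp$ are $MU$-linear, so they
induce a map
\[
T\wedge X\lra\bigvee_{j=1}^r\Sigma^{|c_j|}T.
\]
Let $N$ be obtained from the part of $T_*(X)$ in degrees congruent to $i$ by
setting $v_n=1$. We get a homomorphism of $\F_p[v_m]$-modules
\[
\varphi\colon N\lra\F_p[v_m]^r.
\]

The determinant of the vectors $\varphi(y_l)$ is the image of
$\det(\pair{c_j}{y_l})$. The latter is homogeneous, so its monomial $v_m^b$
cannot cancel when we set $v_n=1$. Thus the image of $\varphi$ has rank~$r$. It
is a submodule of a finitely generated free module over a principal ideal
domain, so it is free. Hence $N/v_mN$ has dimension at least $r$ over~$\F_p$.
The cofibre sequence for multiplication by $v_m$ gives an injection
\[
T_*(X)/v_mT_*(X)\lra K(n)_*(X),
\]
and therefore $d_n^i(X)\geq r$.

This proves the theorem when $d_n^i(X)$ is finite. Suppose that
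$\kappa=d_n^i(X)$ is infinite. There is a subcomplex $X'$ with at most $\kappa$
cells such that $K(n)_*(X')\lra K(n)_*(X)$ is injective, and is surjective in
degrees congruent to~$i$. To find one, start with a subcomplex that carries a
basis in those degrees, adjoin a finite subcomplex to kill each element of the
kernel, and repeat the last step countably often. Then $d_n^i(X/X')=0$, so
$d_m^i(X/X')=0$ by the finite case. It follows that
$d_m^i(X)\leq d_m^i(X')\leq\kappa$.
\end{proof}

\begin{rem}
The theorem does not extend to $m=0$, because $K(\Z,4)$ is $K(1)$-acyclic and
has infinite dimensional rational homology. Nor is there any bound in the
opposite direction: the space $K(\Z,n+2)$ is $K(n)$-acyclic and has infinite
dimensional $K(n+1)$-homology, see~\cite{RW}.
\end{rem}

\section{Spaces with bounded Morava $K$-theories}\label{sec:bounded}

If the $d_n(X)$ have a common finite bound, then they are eventually constant
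by Theorem~\ref{thm:main}. We first determine $P^*(X)$ in this situation. The
downward inductions in the proof are adapted from the proofs
of~\cite[theorem~5.1 and lemma~7.7]{BR}; the second of those is due to Hovey.

\begin{prop}\label{prop:free}
Let $X$ be a space with $d_n(X)=d<\infty$ for all $n\geq m$. Then $P^*(X)$ is a
free $P_*$-module of rank~$d$.
\end{prop}
\begin{proof}
Choose a finite subcomplex $X_0$ and elements $y_1,\ldots,y_d\in P_*(X_0)$
which map to a basis of $K(m)_*(X)$.

\smallskip\noindent
Step 1: \emph{the completed theories.}
Fix $n>m$. For $m\leq j\leq n$ let
\[
\Lambda_j=\F_p[[v_j,\ldots,v_{n-1}]],
\]
viewed as a $P(j)_*$-algebra in which $v_n=1$ and $v_l=0$ for $l>n$. For a
finite complex $W$ put
\[
M_j(W)=\Lambda_j\otimes_{P(j)_*}P(j)^*(W).
\]
By Lemma~\ref{lem:exact}, this module arises from the finitely generated module
$E(j,n)^*(W)$ by setting $v_n=1$ and completing. Both operations are exact, and
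$M_j(W)$ is profinite.

Let $M_j=\lim_WM_j(W)$, where $W$ runs over the finite subcomplexes of~$X$.
Cofiltered limits of profinite groups are exact, and $E(j+1,n)=E(j,n)/v_j$. So
for $j<n$ we have exact sequences
\begin{equation}\label{eq:bockstein}
0\to M_j/v_jM_j\lra M_{j+1}\lra\ker(v_j\colon M_j\to M_j)\to0.
\end{equation}
The $\F_p$-vector space $M_n$ has dimension~$d$. If $M_{j+1}$ is finitely
generated, then so is $M_j/v_jM_j$, and so is $M_j$ by Nakayama's lemma for
profinite modules. Hence each $M_j$ is a finitely generated $\Lambda_j$-module.

For any finitely generated $\Lambda_j$-module $M$, localization at the prime
$(v_j)$ shows that
\begin{equation}\label{eq:rank}
\rank_{\Lambda_j}M\leq\rank_{\Lambda_{j+1}}M/v_jM.
\end{equation}
Thus $\rank M_m\leq\rank M_{m+1}\leq\cdots\leq\rank M_n=d$. Pairing with the
$y_l$ defines a homomorphism
\[
e\colon M_m\lra M_m(X_0)\lra\Lambda_m^d,
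\]
whose image has rank $d$ by Corollary~\ref{cor:det}. So every $M_j$ has
rank~$d$.

\smallskip\noindent
Step 2: \emph{each $M_j$ is free.}
This is clear for $j=n$. Suppose that $M_{j+1}$ is free, and let
$N\subseteq M_j$ be the submodule of elements annihilated by a power of~$v_j$.
Since $v_j$ acts injectively on $\bar M=M_j/N$, the sequence
\[
0\to N/v_jN\lra M_j/v_jM_j\lra\bar M/v_j\bar M\to0
\]
is exact. Its right hand term has rank at least $d$ by~\eqref{eq:rank}, and its
middle term embeds in the free module $M_{j+1}$ of rank~$d$. So $N/v_jN$ is
torsion free of rank zero over $\Lambda_{j+1}$. It therefore vanishes, and
$N=0$ by Nakayama's lemma. Now~\eqref{eq:bockstein} gives
$M_j/v_jM_j\cong M_{j+1}$. As $v_j$ acts injectively on $M_j$, this implies
that $M_j$ is free.

In particular, $M_m$ is free of rank~$d$. Hence $e$ is injective, and so is the
restriction map $M_m\lra M_m(X_0)$.

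\smallskip\noindent
Step 3: \emph{letting $n$ grow.}
Let $N$ be a finitely presented graded $P_*$-module. For all large $n$ we can
write $N=P_*\otimes_SN'$, where $N'$ is a finitely generated graded module over
$S=\F_p[v_m,\ldots,v_{n-1}]$, and we can arrange that $N'$ contains any given
element of~$N$. Then $\Lambda_m\otimes_{P_*}N$ is the completion of $N'$ at the
augmentation ideal of~$S$. The graded module $N'$ embeds in its completion, and
it is free if its completion is free.

Let $c\in P^*(X)$ be non-zero and homogeneous. By~\eqref{eq:lim} it is non-zero
on some finite subcomplex~$W$. By the last paragraph it is then non-zero in
$M_m(W)$ for large $n$, hence in $M_m$, and hence in $M_m(X_0)$ by Step~2. Thus
$P^*(X)$ is isomorphic to its image $Q$ in $P^*(X_0)$.

By Proposition~\ref{prop:images}, $Q$ is the image of $P^*(W)$ for every
sufficiently large finite subcomplex~$W$. Lemma~\ref{lem:exact} shows that $Q$
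is finitely presented, and that for these $W$ the image of $M_m(W)$ in
$M_m(X_0)$ is $\Lambda_m\otimes_{P_*}Q$. By compactness this is also the image
of~$M_m$. So Step~2 gives
\[
\Lambda_m\otimes_{P_*}Q\cong M_m\cong\Lambda_m^d
\]
for every $n>m$. Taking $n$ large, we conclude that $Q$ is free of rank~$d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $\kappa=\sup_nd_n(X)$. The Atiyah-Hirzebruch spectral sequence gives
$\kappa\leq\dim H_*(X;\F_p)$, so we have to prove the reverse inequality.

Suppose first that $\kappa=d$ is finite. By Theorem~\ref{thm:main} there is an
$m\geq1$ with $d_n(X)=d$ for all $n\geq m$. By Proposition~\ref{prop:free} we
can choose a homogeneous basis $c_1,\ldots,c_d$ of $P^*(X)$. The maps
$(c_l)_\sharp$ give a fibre sequence of $MU$-modules
\[
C\lra P\wedge X\lra\bigvee_{l=1}^d\Sigma^{|c_l|}P.
\]
For $j\geq m$ put $C_j=C/(v_m,\ldots,v_{j-1})$. We obtain fibre sequences
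\begin{equation}\label{eq:fibre}
C_j\lra P(j)\wedge X\xrightarrow{\;f_j\;}\bigvee_{l=1}^d\Sigma^{|c_l|}P(j).
\end{equation}
By our choice of products, the components of $f_j$ are the maps associated with
the images of the $c_l$ in $P(j)^*(X)$.

Since $P^*(X)$ is free, the long exact sequences for multiplication by
$v_m,\ldots,v_{j-1}$ show that these images generate $P(j)^*(X)$. By
Corollary~\ref{cor:dual} at height $j$, they therefore generate the dual of the
projective module $v_j^{-1}P(j)_*(X)$, which has rank~$d$. So they form a basis
of the dual, and $v_j^{-1}f_j$ is an equivalence. Thus
\[
v_j^{-1}C_j\simeq*\qquad(j\geq m).
\]

We claim that $v_j^{-1}C\simeq*$ for all $j\geq0$. For $j<m$ this holds because
$v_j$ annihilates $P_*(X)$ and~$P_*$, and for $j=m$ it has just been shown. Let
$j>m$ and assume the claim for all smaller indices. If $m\leq l<j$ and
$v_j^{-1}C_{l+1}\simeq*$, then $v_l$ acts invertibly on $v_j^{-1}C_l$. But
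$v_l^{-1}C_l\simeq*$, so $v_j^{-1}C_l\simeq*$. Descending from $l=j-1$ to $l=m$
proves the claim.

Proposition~\ref{prop:torsion} now applies to each map $C_j\lra P(j)\wedge X$,
and shows that $\pi_*(C_j)$ maps trivially to $H_*(X;\F_p)$. Taking the colimit
of~\eqref{eq:fibre} over $j$, we obtain an injection
\[
H_*(X;\F_p)\lra\bigoplus_{l=1}^d\Sigma^{|c_l|}\F_p.
\]
Hence $\dim H_*(X;\F_p)\leq d$.

If $\kappa$ is infinite, then as in Section~\ref{sec:mono} there is a
subcomplex $X'$ with at most $\kappa$ cells whose inclusion is a
$K(n)$-equivalence for all $n\geq1$. The finite case shows that $X/X'$ has
trivial mod~$p$ homology, so $\dim H_*(X;\F_p)\leq\kappa$.
\end{proof}

\begin{rem}
Unlike Theorem~\ref{thm:main}, Theorem~\ref{thm:limit} does not hold for even
and odd degrees separately. All Morava $K$-theories of $B\Z/p$ are even,
although its mod~$p$ homology is non-zero in every positive degree.
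\end{rem}

\section{$K(n)$-local suspension spectra}\label{sec:local}

By~\cite[theorem~8.6]{HS}, the spectrum $L_{K(n)}X$ is dualizable in the
$K(n)$-local category if and only if $d_n(X)$ is finite.
Following~\cite[definition~2.3.1]{Ro}, a topological group $G$ is
\emph{$K(n)$-locally stably dualizable} if $L_{K(n)}\Sigma^\infty G_+$ is
dualizable. So Theorems~\ref{thm:main} and~\ref{thm:limit} have the following
consequence.

\begin{cor}\label{cor:groups}
Let $1\leq m\leq n$.
\begin{itemize}
\item[(a)] If $X$ is a space and $L_{K(n)}X$ is $K(n)$-locally dualizable, then
$L_{K(m)}X$ is $K(m)$-locally dualizable. In particular, a $K(n)$-locally
stably dualizable group is $K(m)$-locally stably dualizable.
\item[(b)] If a group $G$ is stably dualizable at every positive height, then
either $H_*(G;\F_p)$ is finite or the dimensions of its Morava $K$-theories
tend to infinity.
\end{itemize}
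\end{cor}

Together with Bousfield's theorem, part~(a) gives the tower proposed
in~\cite[remark~2.3.6]{Ro}, in which $K(n)$-equivalence classes of
$K(n)$-locally stably dualizable groups map to the corresponding classes at
each lower positive height.

For a general spectrum, $K(n)$-localization can destroy all $K(m)$-homology, as
it does for $K(m)$ itself when $m<n$. For a space it loses none.

\begin{thm}\label{thm:inj}
For every space $X$ and all $1\leq m\leq n$, the homomorphism
\[
K(m)_*(X)\lra K(m)_*(L_{K(n)}\Sigma^\infty X)
\]
is injective. Hence a map of spaces that is stably null after
$K(n)$-localization induces the zero map on $K(m)$-homology.
\end{thm}
\begin{proof}
We may assume that $m<n$. Write $L=L_{K(n)}\Sigma^\infty X$, and suppose that
$x$ is a non-zero homogeneous element of the kernel. It comes from a class
$x_0$ on a finite subcomplex~$X_0$. The map $X_0\lra L$ factors through a map
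$g$ to a finite spectrum such that $g_*(x_0)=0$. By Lemma~\ref{lem:exact}(b),
after multiplying by a power of $v_m$ we can lift $x_0$ to the kernel
of~$P_*(g)$. This gives an element $y\in P_*(X)$ which is non-zero in
$K(m)_*(X)$ and zero in~$P_*(L)$.

By Corollary~\ref{cor:det} there is a class $c\in P^k(X)$ such that
$\pair{c}{y}$ contains a monomial~$v_m^b$. With $T$ as in
Section~\ref{sec:mono}, let $T'=T/v_m^{b+1}$. This is a left $P$-module, and
$\pair{c}{y}$ has non-zero image in
\[
T'_*=\F_p[v_m,v_n^{\pm1}]/(v_m^{b+1}).
\]
The spectrum $T'$ has a finite filtration whose quotients are suspensions of
$K(n)$, so it is $K(n)$-local. Hence the composite
$X\lra\Sigma^kP\lra\Sigma^kT'$ extends over~$L$. Its $P$-linear extension
$P\wedge X\lra\Sigma^kT'$ then factors through $P\wedge L$, so it
annihilates~$y$. This is a contradiction.
\end{proof}

For finite complexes, Theorem~\ref{thm:inj} follows from Hovey's determination
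of the Bousfield class of the $K(n)$-local sphere~\cite{Ho}. It is a
homological counterpart of the weak chromatic splitting conjecture stated
there, which asks for a retraction of spectra. Counterexamples to that
conjecture for the $p$-complete sphere are given in~\cite{O}.

\end{document}
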